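\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\Kbar}{\overline K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Betti coordinates and Vojta's conjecture]{Lattice points in Betti coordinates\\ and Vojta's conjecture over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

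\begin{document}

\begin{abstract}
We prove Vojta's conjecture, with the counting function truncated at level one, for the rational points of every variety of maximal Albanese dimension over the function field of a complex curve. The Albanese variety may vary with the point of the curve in an arbitrary way. For a simple abelian variety we replace the conjectured error term $\epsilon h$ by $O(h^\epsilon)$. The proof turns the tangencies between a section and a subscheme into lattice points on a definable set, and counts them by the Pila--Wilkie theorem and an Ax--Schanuel theorem.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is Vojta's conjecture over function fields. Let $S$ be a smooth connected projective curve over $\CC$ and let $K=\CC(S)$. A $K$-rational point $P$ of a projective variety $X$ is a section of a model of $X$ over $S$. If $D$ is an effective divisor not containing $P$, the height $h_D(P)$ counts the intersections of this section with $D$ with their multiplicities, while $N^{(1)}(D,P)$ counts each of them once. Vojta \cite{Vo} predicts a sharp comparison between the two numbers.

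We prove it when $X$ has maximal Albanese dimension, that is, when over $\Kbar$ it has a morphism to an abelian variety which is generically finite onto its image.

\begin{thm}\label{main}
Let $X$ be a smooth, projective, geometrically irreducible variety over $K$ of maximal Albanese dimension. Let $D$ be a reduced effective divisor on $X$, let $H$ be an ample divisor and let $\epsilon>0$. There is a proper closed subset $E$ of $X$ such that
\[ h_{K_X+D}(P)\le N^{(1)}(D,P)+\epsilon\,h_H(P)+O(1) \]
for all $P\in X(K)$ outside $E$.
\end{thm}

For curves the inequality is known, even for algebraic points \cite{Ya1}. In higher dimension the closest earlier results are Yamanoi's truncated second main theorems \cite{Ya2}, \cite{Ya3} for holomorphic curves in a \emph{constant} abelian variety or variety of maximal Albanese dimension. For algebraic tori over function fields, see \cite{CZ} and \cite{GNSW}.

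Less was available for a varying abelian variety $A$. If $A$ has trace zero, Buium \cite{Bu2} bounded the intersection multiplicities, which gives $h_D\le cN^{(1)}+O(1)$ for some constant $c$. To our knowledge, the constant $1+\epsilon$ had been reached only for elliptic curves, where the tangencies are understood very precisely \cite{CDMZ}, \cite{UU}. For a blow-up of $A$, Theorem \ref{main} is the function field form of the bound for generalized greatest common divisors predicted by Silverman \cite{Si2}. Stronger bounds for the multiples of one point and particular centres are in \cite{GHT}, \cite{BCT}. Finally, the case where $D=0$ and $X$ is of general type is not new, although our proof of it is different. It is covered by the work on the geometric Mordell--Lang conjecture \cite{Bu1}, \cite{Hr} and by that of Xie--Yuan \cite{XY} and G.~Gao \cite{Ga} on the geometric Bombieri--Lang conjecture.

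The method often gives much more than the conjecture asks for. Below, $h\ge1$ is a height attached to an ample divisor, and $h_Z$ counts the intersections with a subscheme $Z$.

\begin{thm}\label{simple}
Let $A$ be a geometrically simple abelian variety over $K$. Let $D$ be a reduced effective divisor, let $Z$ be a closed subscheme of codimension at least two, and let $\epsilon>0$. Then
\[ h_D(P)-N^{(1)}(D,P)\ll h(P)^\epsilon \qquad\text{and}\qquad h_Z(P)\ll h(P)^\epsilon \]
for all $P\in A(K)$ outside $D$ and outside $Z$ respectively.
\end{thm}

Theorem \ref{main} also yields the height bound expected for Campana's orbifold points.

\begin{cor}\label{campana}
Let $X$ be as in Theorem \ref{main}. Let $D_i$ be distinct prime divisors and $m_i\ge2$ integers such that $K_X+\sum(1-1/m_i)D_i$ is big. Fix a model of $X$ and a finite subset of $S$. Consider the sections whose intersections with each $D_i$, away from this subset, all have multiplicity at least $m_i$. Outside a proper closed subset of $X$, they have bounded height.
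\end{cor}

We count points in Betti coordinates, as Masser and Zannier did for torsion values \cite{MZ}. Only the period attached to an intersection is rational, and the intersection point itself is arbitrary. The technique of counting such parameters by blocks, and of applying an Ax--Schanuel theorem when the intersection moves along a block, is found in \cite{CMPZ} and \cite{HP}. No Galois conjugates appear here. To obtain a Zariski closed exceptional set, we apply the counting theorem in many cubes of one fixed size, uniformly over all affine subspaces.

\begin{rmk}
The results apply over each fixed finite extension of $K$. We do not prove the form of Vojta's conjecture in which the field of definition of $P$ varies and a discriminant term appears. We make no claim of effectivity.
\end{rmk}

\section{Preliminaries}

Let $Z$ be a closed subscheme of a projective variety $X$ over $K$. Choose a projective model of $X$ over $S$ and a closed subscheme $\cZ$ of it with generic fibre $Z$. We use the same letter for $P\in X(K)$ and for the corresponding section. For $P\notin Z$ and $v\in S$, let $\lambda_v(Z,P)$ be the multiplicity of $P^{-1}(\cZ)$ at $v$. Put
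\[ h_Z(P)=\sum_v\lambda_v(Z,P),\qquad N^{(1)}(Z,P)=|\{v:\lambda_v(Z,P)\ge1\}|,\]
\[ \tau(Z,P)=|\{v:\lambda_v(Z,P)\ge2\}|. \]
Another choice of models changes $\lambda_v$ by a bounded amount, and only for $v$ in a fixed finite set. Likewise, if $f$ is a morphism and $Z'\subseteq f^{-1}(Z)$ as schemes, then
\begin{equation}\label{functorial}
\lambda_v(Z',P)\le\lambda_v(Z,f(P))+c_v,
\end{equation}
with $c_v=0$ for almost all $v$; see \cite{Si1}. A finite extension of $K$ multiplies the three functions above by its degree, up to $O(1)$. We may therefore enlarge $K$ in all our proofs, replacing an exceptional set by the union of its conjugates at the end. The constants implied by $\ll$ and $O$ never depend on $P$.

From now on $A$ is an abelian variety of dimension $g$ over $K$, all of whose abelian subvarieties are defined over $K$, and $Z$ is a closed subscheme of $A$. The following fact is essentially Buium's \cite{Bu2}. As we allow a non-zero trace, we prove it in the Appendix.

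\begin{prop}\label{mult}
The numbers $\lambda_v(Z,P)$, for $v\in S$ and $P\in A(K)\setminus Z$, are bounded.
\end{prop}

So the problem is to estimate $\tau$. There is an evident obstruction.

\begin{defn}
Let $B\ne0$ be an abelian subvariety of $A$. A coset $P+B$ is \emph{singular} for $Z$ if, over $\Kbar$, the restriction to $P+B$ of the ideal of $Z$ vanishes to order at least two along some prime divisor of $P+B$. This includes the case $P+B\subseteq Z$.
\end{defn}

All the results of the Introduction will follow from the next statement.

\begin{thm}\label{count}
Let $\epsilon>0$.
\begin{enumerate}
\item[(a)] We have $\tau(Z,P)\ll h(P)^\epsilon$ for the points $P\in A(K)\setminus Z$ which lie on no singular coset.
\item[(b)] There is a finite set $\mathfrak B$ of non-zero abelian subvarieties of $A$ such that
\[ \tau(Z,P)\le\epsilon\,h(P)+O(1) \]
whenever $P\in A(K)\setminus Z$ and no coset $P+B$ with $B\in\mathfrak B$ is singular.
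\end{enumerate}
\end{thm}

For an example, let $A$ be the square of an elliptic curve with a point $Q$ of positive canonical height, and let $Z$ be defined by the square of the ideal of the origin. For fixed coprime $a,b$ and $P=(anQ,bnQ)$, both $\tau(Z,P)$ and $h(P)$ grow like $n^2$. Hence the hypothesis in (a) cannot be dropped, and $\mathfrak B$ has to depend on $\epsilon$.

\medskip

We now recall the functional transcendence that we need. Let $Y$ be a smooth irreducible complex variety, $\cB\to Y$ a polarized abelian scheme and $y$ a section. Let $\HH$ be the local system of periods, and let $\VV$ be the local system of pairs $(z,k)\in\Lie\cB\times\ZZ$ with $\exp z=ky$. The extension
\[ 0\longrightarrow\HH\longrightarrow\VV\longrightarrow\ZZ\longrightarrow0 \]
is an admissible graded-polarizable variation of mixed Hodge structure, in which $F^0$ is the kernel of the map to $\Lie\cB$. Let $G$ and $\widetilde G$ be the identity components of the Zariski closures of the monodromy groups of $\HH$ and $\VV$. A \emph{period matrix} of $\VV$ is the matrix of pairings between a flat basis and an algebraic basis of the dual bundle. We use the following case of the theorem of Bakker and Tsimerman.

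\begin{thm}[{\cite[Theorem 1.1]{BT}}]\label{AS}
Let $\gamma$ be a non-constant holomorphic map from a disc to $Y$ with Zariski dense image. The coordinates of $\gamma$ and the entries of a period matrix of $\VV$ along $\gamma$ generate a field of transcendence degree at least $\dim\widetilde G+1$ over $\CC$.
\end{thm}

The description of $\widetilde G$ is due to Andr\'e \cite{An}. We derive the form in which we use it.

\begin{lem}\label{monodromy}
There is an abelian subscheme $\cB'\subseteq\cB$, of relative dimension $m'$, such that $\dim\widetilde G=\dim G+2m'$. Moreover, the real coordinates of a logarithm of $y$ in a basis of periods are locally constant modulo the real span of the periods of $\cB'$.
\end{lem}

\begin{proof}
The kernel of $\widetilde G\to G$ is a monodromy invariant subspace $N$ of a fibre of $\HH_\QQ$. By \cite[Theorem 1]{An}, $\widetilde G$ is normal in the generic Mumford--Tate group. So $N$ is a subvariation of Hodge structure, and it is the rational homology of an abelian subscheme $\cB'$.

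The monodromy of $\VV_\QQ/N$ factors through that of $\HH$, whose Zariski closure is reductive. So the space of flat global sections of $\VV_\QQ/N$ maps onto $\QQ$. By the theorem of the fixed part \cite{SZ}, this space is a constant mixed Hodge substructure. In an extension of $\QQ$ by a Hodge structure of weight $-1$, the element $1$ has a unique real lift in $F^0$. It follows that this lift is flat in $\VV_\RR/N_\RR$. If $\beta\in\HH_\RR$ is the vector of real coordinates of $\log y$, the lift is $(\log y,1)-\beta$. Since $(\log y,1)$ is flat, so is $\beta$ modulo $N_\RR$.
\end{proof}

\section{On analytic ``blocks''}

By \emph{definable} we mean definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$, which has analytic cell decomposition \cite{DM}. A \emph{block} of dimension $k$ is a connected definable set, regular of dimension $k$, contained in the regular part of a semialgebraic set of dimension $k$. Pila refined the counting theorem of \cite{PW} as follows.

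\begin{thm}[{\cite[Theorem 3.6]{Pi}}]\label{pila}
Let $(\Lambda_p)$ be a definable family of subsets of $\RR^n$ and let $\eta>0$. There are a constant $c$ and finitely many definable families of blocks, with parameters $(p,q)$ and contained in $\Lambda_p$, with this property. For every $p$ and every $R\ge1$, at most $cR^\eta$ of these blocks cover the rational points of $\Lambda_p$ of height at most $R$.
\end{thm}

We need a variant which takes a map into account. Given a definable map $\theta$ on $\Lambda\subseteq\RR^n$, an \emph{analytic block} is a connected definable real analytic submanifold of $\RR^n$ which is contained in $\Lambda$, lies in a semialgebraic set of its own dimension, and on which $\theta$ is analytic. All our cubes are closed and have edges parallel to the axes.

\begin{lem}\label{blocks}
Let $(\Lambda_p,\theta_p)$ be a definable family of sets and maps, and let $\eta>0$. There is $c\ge1$ such that, for every $p$, every affine subspace $L$ and every cube $Q$ of side $R\ge1$, the integer points of $\Lambda_p\cap L\cap Q$ are covered by at most $cR^\eta$ analytic blocks contained in $\Lambda_p\cap L$.
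\end{lem}

\begin{proof}
Add $L$ and a translation vector to the parameters. It is then enough to treat the integer points of $\Lambda_p$ of height at most $R$. We use induction on $k=\max\dim\Lambda_p$. For $k=0$ the sets have bounded cardinality.

In general, apply Theorem \ref{pila} with $\eta/2$. Decompose each of the resulting families into analytic cells on which $\theta$ is analytic, putting the parameters first. A fibre of a cell which has the dimension of the block containing it is an analytic block. The other fibres form finitely many definable families of dimension less than $k$. To these we apply the induction hypothesis with $\eta/2$.
\end{proof}

\begin{lem}\label{arc}
Let $M$ be an analytic block on which $\theta$ is not constant. There is an analytic arc $\mu:(0,1)\to M$, whose coordinates are algebraic functions, which has the same affine span as $M$ and on which $\theta$ is not constant.
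\end{lem}

\begin{proof}
Some non-empty open subset of $M$ is open in the smooth locus of a semialgebraic set. So there is an analytic semialgebraic chart $\varphi$ from an open ball to $M$. By analytic continuation, the image of $\varphi$ has the same affine span as $M$, and $\theta\circ\varphi$ is not constant. Finitely many points of the ball witness these two facts, and so do any points close enough to them. By Weierstrass approximation, some polynomial arc inside the ball passes close enough to all of them. Compose it with $\varphi$.
\end{proof}

Finally, we record a standard covering estimate.

\begin{lem}\label{cover}
In a definable family of subsets of $[-1,1]^n$ of dimension at most $k$, each set meets $O(\delta^{-k})$ cubes of any grid of mesh $\delta\le1$.
\end{lem}

\begin{proof}
For $k=0$ this is uniform finiteness. Let $k>0$. Shifting the grid changes the count by a bounded factor. So we may assume that the $O(1/\delta)$ hyperplanes of the grid which meet the set cut it in dimension less than $k$. A cube which meets the set either contains one of its boundedly many connected components or meets one of these slices. The slices belong to a definable family, and we conclude by induction.
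\end{proof}

\section{Proof of Theorem \ref{count}}

The argument has four steps.

\begin{enumerate}
\item \textbf{Passing to Betti coordinates:} the points counted by $\tau(Z,P)$ give integer points on a member of a fixed definable family.
\item \textbf{What an algebraic arc forces:} an algebraic arc in this set, along which the point of tangency moves, produces a singular coset through $P$.
\item \textbf{An estimate in one cube:} if a cube contains many integer points, there is such a coset whose direction is generated by short periods.
\item \textbf{Summing over the cubes:} one large cube gives (a), and many cubes of a fixed size give (b).
\end{enumerate}

\medskip
\noindent\textbf{4.1 Passing to Betti coordinates:}
\medskip

Let $A_0$ be the $K/\CC$-trace of $A$. By the Lang--N\'eron theorem, the group $A(K)/A_0(\CC)$ is finitely generated, and the canonical height is positive definite on its tensor product with $\RR$; see \cite{Co}. In particular $A(K)/kA(K)$ is finite for every $k\ge1$. So, given an isogeny $A'\to A$, all points of $A(K)$ lift to $A'$ over one finite extension of $K$. Since isogenies are \'etale, singular cosets for $Z$ and for its preimage correspond. We may thus assume that $A$ is principally polarized with a full level structure of level at least $3$.

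Let $S^\circ\subseteq S$ be a dense open set over which $A$ extends to an abelian scheme $\cA$, and let $\cZ$ be the closure of $Z$ in $\cA$. Cover $S^\circ$ by finitely many simply connected semialgebraic open sets. It suffices to count the places $v$ in one of them, say $U$.

A basis of periods on $U$ gives real linear isomorphisms $\Omega(t):\RR^{2g}\to\Lie\cA_t$, which we extend $\CC$-linearly to $\CC^{2g}$. The map
\[ e(t,u)=\exp_t(\Omega(t)u) \]
is holomorphic on $U\times\CC^{2g}$. For an abelian subvariety $B$, let $H_B\subseteq\RR^{2g}$ be the real span of its periods. Every $P\in A(K)$ can be written as $P(t)=e(t,\beta_P(t))$, with a real analytic \emph{Betti map} $\beta_P:U\to\RR^{2g}$ such that $\Omega\beta_P$ is holomorphic. For $P\in A_0(\CC)$ the map $\beta_P$ is constant.

By Peterzil and Starchenko \cite{PS}, the uniformization of the universal abelian variety is definable on a fundamental set. Hence $e$ is definable on $U\times[-1,1]^{2g}$, and each $\beta_P$ is definable and bounded. Indeed, a section over $U$ has a definable lift to the fundamental set, continuous on each of finitely many cells. On each cell, a continuous lift differs from this one by a single deck transformation.

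Fix generators $P_1,\dots,P_r$ of $A(K)/A_0(\CC)$. For $p=(n,w)\in\RR^r\times\RR^{2g}$ and $\mu\in\RR^{2g}$, put
\[ \beta_p=n_1\beta_{P_1}+\dots+n_r\beta_{P_r}+w,\qquad \sigma_{p,\mu}(t)=e(t,\beta_p(t)-\mu). \]
Each $\sigma_{p,\mu}$ is a holomorphic section of $\cA$ over $U$. We say that $p$ \emph{represents} $P$ if $\sigma_{p,0}=P$ on $U$. By positive definiteness, every $P$ has a representative with
\begin{equation}\label{size}
\beta_p(U)\subseteq[-T,T]^{2g},\qquad T=c_0\,h(P)^{1/2},
\end{equation}
where $c_0\ge1$ is independent of $P$. With the supremum norm, define
\[ \cT_p=\{(\mu,t)\in\RR^{2g}\times U:\ \|\beta_p(t)-\mu\|<1,\ \ 2\le\operatorname{ord}_t\sigma_{p,\mu}^{-1}(\cZ)<\infty\}. \]
These sets form a definable family. The lower bound on the order says that the local equations of $\cZ$ vanish along $\sigma_{p,\mu}$ at $t$ together with their first derivatives. The upper bound says that $t$ is isolated in $\sigma_{p,\mu}^{-1}(\cZ)$. Let $\Lambda_p$ be the projection of $\cT_p$ to $\RR^{2g}$. By definable choice, there is a definable family of maps $\theta_p:\Lambda_p\to U$ with $(\mu,\theta_p(\mu))\in\cT_p$.

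For fixed $p$ and $\mu$, the set of $t$ with $(\mu,t)\in\cT_p$ is discrete, so its cardinality is uniformly bounded. If $p$ represents $P\notin Z$, then $\sigma_{p,\mu}=P$ for every $\mu\in\ZZ^{2g}$. Therefore
\begin{equation}\label{reduction}
|\{v\in U:\lambda_v(Z,P)\ge2\}|\ll|\Lambda_p\cap\ZZ^{2g}|.
\end{equation}
In the other direction, the inequality $\|\beta_p(t)-\mu\|<1$ shows that $\theta_p$ takes a given value on at most $4^g$ integer points.

\medskip
\noindent\textbf{4.2 What an algebraic arc forces:}
\medskip

\begin{prop}\label{functional}
Let $p$ represent $P\in A(K)\setminus Z$. Let $\mu:(0,1)\to\Lambda_p$ be an analytic arc whose coordinates are algebraic functions, and suppose that $t(s)=\theta_p(\mu(s))$ is analytic and not constant. Let $B$ be an abelian subvariety such that the arc lies in $\mu_0+H_B$ for some $\mu_0\in\ZZ^{2g}$, but in no translate of $H_{B'}$ with $B'\subsetneq B$. Then $B\neq0$ and $P+B$ is singular for $Z$.
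\end{prop}

\begin{proof}
Subtracting $\mu_0$ from $\mu$ and from $w$, we may assume that $\mu_0=0$; we only use that $(\mu(s),t(s))\in\cT_p$. Let $\cB\subseteq\cA$ extend $B$, put $m=\dim B$, and let $\mathcal W\subseteq\cB$ be the preimage of $\cZ$ under $y\mapsto P-y$. The arc
\[ y(s)=e(t(s),\mu(s)) \]
lies in $\mathcal W$. If $B=0$, then $P(t)\in\cZ$ for infinitely many $t$, contrary to $P\notin Z$. So $m\ge1$ and $\mu$ is not constant. If $P+B\subseteq Z$ there is nothing to prove, so we exclude this case.

Let $Y$ be the Zariski closure of the arc $y$ in $\cB$. It is irreducible, it dominates $S^\circ$, and $\dim Y\le m$. We extend $\mu,t,y$ holomorphically to a small disc centred at a general point of $(0,1)$. We regard $K\subseteq\CC(y)=\CC(Y)$ as fields of meromorphic functions on this disc.

\smallskip
\emph{The monodromy.} Pull $\cB$ back to the smooth locus of $Y$, and apply Lemma \ref{monodromy} to the tautological section. The resulting subscheme comes from an abelian subvariety $B'\subseteq B$. For real $s$, the vector $\mu(s)$ gives the real coordinates of a continuous logarithm of $y(s)$. So $\mu$ is constant modulo $H_{B'}$, and our hypothesis gives $B'=B$. Thus $\dim\widetilde G=\dim G+2m$. Since $Y$ dominates $S^\circ$, the group $G$ is also the connected monodromy group of $\cB\to S^\circ$.

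\smallskip
\emph{The transcendence degrees.} Choose a basis $\omega_1,\dots,\omega_{2m}$ of $H^1_{\mathrm{dR}}(B/K)$ whose first $m$ members are invariant differentials. Let $\Pi$ be its period matrix at $t(s)$. The Gauss--Manin connection has regular singularities, so $\trdeg_KK(\Pi)=\dim G$.

In suitable bases, the non-constant entries of a period matrix of $\VV$ are among those of $\Pi$ and $2m$ further functions. Of these, $m$ are the coordinates $\omega_j(\Omega(t)\mu)$, $j\le m$, of the logarithm of $y$, and they belong to $\CC(\Pi,\mu)$. Discarding the other $m$, we get from Theorem \ref{AS}
\[ \trdeg_\CC\CC(y,\Pi,\mu)\ge(\dim G+2m+1)-m=m+\dim G+1. \]
On the other hand, $y$ contributes $\dim Y\le m$, then $\Pi$ contributes at most $\dim G$, and $\mu$ contributes at most $1$. So equality holds at each stage, with two consequences.
\begin{itemize}
\item[(i)] We have $\dim Y=m$. The point $y$ is generic, over the algebraic closure of $K(\Pi)$, on a prime divisor $Y_1$ of $B_{\Kbar}$, which is a component of the geometric generic fibre of $Y$.
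\item[(ii)] The variable $s$ is transcendental over $\CC(y,\Pi)$. Hence this field is linearly disjoint over $\CC$ from any field of algebraic functions of $s$.
\end{itemize}

\smallskip
\emph{The tangency.} Let $f$ belong to the ideal of $\mathcal W$ at the generic point of $Y$, and put $F(t,u)=f(e(t,u))$ for $u\in H_B\otimes\CC$. Since $\sigma_{p,\mu}(t)=P(t)-e(t,\mu)$, the definition of $\cT_p$ gives, in a local coordinate $t$,
\[ F(t(s),\mu(s))=0,\qquad \frac{\partial F}{\partial t}(t(s),\mu(s))=0. \]
Differentiate the first identity and use the second. We obtain
\begin{equation}\label{envelope}
\xi\bigl(\Omega(t)\mu'(s)\bigr)=0,
\end{equation}
where $\xi=\sum_{j\le m}f_j(y)\omega_j$ is the differential of $f$ along the fibre of $\cB$ at $y$, with $f_j(y)\in\CC(y)$.

Write $\mu'(s)=\sum_k\varphi_k(s)u_k$, with $u_k\in H_B$ and with linearly independent real algebraic functions $\varphi_k$. Each $\Omega(t)u_k$ is an element of $\Lie B\otimes_KK(\Pi)$. So \eqref{envelope} and (ii) give $\xi(\Omega(t)u_k)=0$ for all $k$.

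Suppose that $\xi\ne0$. Then $\ker\xi$ is the tangent space of $Y_1$ at $y$. By (i), the invariant vector fields $\Omega(t)u_k$ are tangent to $Y_1$ at a generic point, so they preserve its ideal. In characteristic zero this means that they lie in the Lie algebra of the connected stabilizer $B''$ of $Y_1$. As $u_k$ is real, it follows that $u_k\in H_{B''}$. So the arc $\mu$ lies in a translate of $H_{B''}$. But $B''\ne B$, because $Y_1$ is a divisor, and this contradicts our hypothesis.

Hence $\xi=0$ for every $f$. So the ideal of $\mathcal W$ vanishes to order at least two along $Y_1$, and the divisor $P-Y_1$ shows that $P+B$ is singular.
\end{proof}

\medskip
\noindent\textbf{4.3 An estimate in one cube:}
\medskip

Proposition \ref{functional} alone gives no bound on the degree of $B$. We obtain one by repeating the count inside smaller and smaller subspaces.

For a non-empty set $\Sigma\subseteq\ZZ^{2g}$, let $B(\Sigma)$ be the smallest abelian subvariety $B$ such that $H_B$ contains all differences of elements of $\Sigma$. It exists because $H_B\cap H_{B'}=H_{(B\cap B')^0}$. Let $\mathfrak B_R$ be the set of the non-zero $B(\Sigma)$, where $\Sigma$ lies in some cube of side $R$. There are only finitely many such $\Sigma$ up to translation, so $\mathfrak B_R$ is finite.

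\begin{prop}\label{cube}
For every $\eta>0$ there is $c(\eta)$ with the following property. Let $R\ge1$, let $p$ represent $P\in A(K)\setminus Z$, and suppose that no coset $P+B$ with $B\in\mathfrak B_R$ is singular. Then every cube of side $R$ contains at most $c(\eta)R^\eta$ integer points of $\Lambda_p$.
\end{prop}

\begin{proof}
Let $C=cR^{\eta/(g+1)}$ be the bound of Lemma \ref{blocks} for the exponent $\eta/(g+1)$. Suppose that the set $\Sigma_0$ of integer points of $\Lambda_p$ in the cube has more than $4^gC^{g+1}$ elements.

We construct $\Sigma_0\supseteq\Sigma_1\supseteq\dots\supseteq\Sigma_{g+1}$. Given $\Sigma_i$, let $L_i$ be the translate of $H_{B(\Sigma_i)}$ which contains it. By Lemma \ref{blocks}, there is an analytic block $M_i\subseteq\Lambda_p\cap L_i$ such that $\Sigma_{i+1}=\Sigma_i\cap M_i$ has at least $|\Sigma_i|/C$ elements.

The subvarieties $B(\Sigma_i)$ decrease, so $B(\Sigma_i)=B(\Sigma_{i+1})$ for some $i\le g$. Call this subvariety $B$. The block $M_i$ lies in an integer translate of $H_B$. Since it contains $\Sigma_{i+1}$, it lies in no translate of $H_{B'}$ with $B'\subsetneq B$. Since $|\Sigma_{i+1}|>4^g$, the map $\theta_p$ is not constant on it.

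Lemma \ref{arc} now gives an arc to which Proposition \ref{functional} applies. So $B\ne0$ and $P+B$ is singular. As $B\in\mathfrak B_R$, this is a contradiction.
\end{proof}

\medskip
\noindent\textbf{4.4 Summing over the cubes:}
\medskip

Choose a representative $p$ of $P$ which satisfies \eqref{size}.

\begin{itemize}
\item For (a), note that $\Lambda_p$ lies in one cube of side $2T+2$. By Proposition \ref{cube} with $\eta=2\epsilon$, it contains $O(h(P)^\epsilon)$ integer points. We conclude by \eqref{reduction}.

\item For (b), fix $R\ge1$ and suppose that no $P+B$ with $B\in\mathfrak B_R$ is singular. If $T<R$, the number of integer points of $\Lambda_p$ is bounded in terms of $R$. Let $T\ge R$. The sets $T^{-1}\beta_p(U)$ belong to a definable family of dimension at most two, and $\Lambda_p$ lies within distance $1$ of $\beta_p(U)$. By Lemma \ref{cover}, $\Lambda_p$ is covered by $O(T^2/R^2)$ cubes of side $R$. By Proposition \ref{cube} with $\eta=1$, each of them contains $O(R)$ of its integer points. Hence
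\[ |\Lambda_p\cap\ZZ^{2g}|\ll\frac{T^2}{R}\ll\frac{h(P)}{R}, \]
with constants independent of $R$. Take $R$ large in terms of $\epsilon$, and let $\mathfrak B$ be the union of the sets $\mathfrak B_R$ attached to the finitely many $U$. Then \eqref{reduction} gives (b). \qed
\end{itemize}

\section{Proof of Theorems \ref{main} and \ref{simple}}

\begin{proof}[Proof of Theorem \ref{simple}]
The only coset to consider is $A$ itself. It is not singular for the reduced divisor $D$. Nor is it singular for the subscheme $Z^{(2)}$ defined by the square of the ideal of $Z$, which contains no divisor. By Proposition \ref{mult},
\[ h_D(P)-N^{(1)}(D,P)\ll\tau(D,P)+1,\qquad h_Z(P)\ll\tau(Z^{(2)},P)+1. \]
Now apply Theorem \ref{count}(a).
\end{proof}

For Theorem \ref{main} we must locate the singular cosets. Let $V\subseteq A$ be a geometrically irreducible subvariety of dimension $n\ge1$, with connected stabilizer $B_V$. Let $Z$ be a closed subscheme of $A$ whose support is a proper subset of $V$. We call $Z$ \emph{admissible} if it is generically reduced along each of its geometric components which has dimension $n-1$ and maps onto $V/B_V$.

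\begin{lem}\label{generic}
If $Z$ is admissible and $\epsilon>0$, then $\tau(Z,P)\le\epsilon h(P)+O(1)$ for all $P\in V(K)$ outside a proper closed subset of $V$.
\end{lem}

\begin{proof}
By Theorem \ref{count}(b), it suffices to fix $B\ne0$ and to show that $P+B$ is not singular for $P$ in a dense open subset of $V$. Put $m=\dim B$ and let $W$ be the image of $V$ in $A/B$. Over a general point of $W$, the fibre of a component $Z'$ of $Z$ is empty or has dimension $\dim Z'-\dim W$.

If $V$ is not stable under $B$, then $n<\dim W+m$. These fibres then have dimension at most $m-2$, so they contain no divisor of the coset.

If $V$ is stable under $B$, then $B\subseteq B_V$ and $n=\dim W+m$. Divisors in the general fibre come only from components of dimension $n-1$ which map onto $W$, and hence onto $V/B_V$. Along these components $Z$ is generically reduced. By generic smoothness, the general fibre of $Z$ is generically reduced along its components of dimension $m-1$. So the general coset is not singular.
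\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $n=\dim X\ge1$. After enlarging $K$, we have a morphism $f:X\to A$ which is generically finite onto its image $V$. We may also assume that the prime divisors below are geometrically irreducible. Normalizing $h_H\ge1$, we have $h(f(P))\ll h_H(P)$. We always discard the points $P$ whose images lie in the subschemes $Z_i$ that we introduce.

Let $Z_0$ be $f(D)$ with its reduced structure. It is admissible, and $D\subseteq f^{-1}(Z_0)$ because $D$ is reduced. By \eqref{functorial} and Proposition \ref{mult},
\begin{equation}\label{D}
h_D(P)-N^{(1)}(D,P)\ll\tau(Z_0,f(P))+1.
\end{equation}

Next we choose a canonical divisor. Put $W=V/B_V$ and let $\pi:A\to A/B_V$ be the projection. Take an invariant form $\alpha$ of degree $\dim W$ on $A/B_V$ whose restriction vanishes nowhere on some smooth dense open subset $W^\circ$ of $W$. Take an invariant form $\alpha'$ of degree $\dim B_V$ on $A$ which is non-zero on $B_V$. The open subset $V^\circ=\pi^{-1}(W^\circ)$ of $V$ is smooth, and $\pi^*\alpha\wedge\alpha'$ generates its canonical sheaf. The pull-back of this form to $X$ is regular and non-zero. Its divisor $\sum_{i\ge1}a_iF_i$, with the $F_i$ prime and $a_i>0$, is a canonical divisor.

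For each $i\ge1$ we define an admissible subscheme $Z_i$ with $2F_i\subseteq f^{-1}(Z_i)$.
\begin{itemize}
\item Suppose that $f(F_i)$ has dimension $n-1$ and maps onto $W$. Then it meets $V^\circ$, so $f$ is ramified along $F_i$, with index at least two. We take for $Z_i$ the reduced scheme $f(F_i)$.
\item Otherwise, we define $Z_i$ by the square of the ideal of $f(F_i)$ in $A$.
\end{itemize}
By \eqref{functorial}, outside a fixed finite set of places, $\lambda_v(F_i,P)\ge1$ implies $\lambda_v(Z_i,f(P))\ge2$. By \eqref{functorial} and Proposition \ref{mult}, all the $\lambda_v(F_i,P)$ are bounded. Hence
\begin{equation}\label{KX}
h_{K_X}(P)=\sum_{i\ge1}a_ih_{F_i}(P)+O(1)\ll\sum_{i\ge1}\tau(Z_i,f(P))+1.
\end{equation}
Add \eqref{D} and \eqref{KX}, and apply Lemma \ref{generic} to each $Z_i$ with a sufficiently small value of $\epsilon$. The preimage in $X$ of a proper closed subset of $V$ is a proper closed subset, so the theorem follows.
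\end{proof}

\begin{proof}[Proof of Corollary \ref{campana}]
Put $D=\sum D_i$ and $\Delta=\sum(1-1/m_i)D_i$. The points in question satisfy $N^{(1)}(D,P)\le\sum h_{D_i}(P)/m_i+O(1)$. So Theorem \ref{main} gives $h_{K_X+\Delta}\le\epsilon h_H+O(1)$ outside a proper closed subset. Since $K_X+\Delta$ is big, there is $c>0$ with $h_{K_X+\Delta}\ge ch_H-O(1)$ outside another one. Take $\epsilon<c$.
\end{proof}

\section*{Appendix}

Here we prove Proposition \ref{mult}. We keep the reductions and the notation of \S4.1, which did not use it.

\begin{proof}
First let $v\in U$. Cover $\cA$ by finitely many affine open sets, and on each choose finitely many generators $f$ of the ideal of $\cZ$. The functions $f\circ\sigma_{p,\mu}$, restricted to the open sets where they are defined and $\|\beta_p(t)-\mu\|<1$, form a definable family of holomorphic functions. If one of them has a zero of finite order $k$, then it takes some small non-zero value at $k$ distinct isolated points. By o-minimality, $k$ is bounded. This settles all $v\in S^\circ$.

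It remains to treat one fixed place $v$, for which we use jets in the manner of \cite{Bu1}, \cite{Bu2}. The N\'eron model $\mathcal N$ of $A$ is quasi-projective, and all sections pass through it. So we may compute $\lambda_v$ with the closure of $Z$ in $\mathcal N$. The groups
\[ J_k=\mathcal N(\mathcal O_v/\mathfrak m_v^{k+1}) \]
are commutative algebraic groups over $\CC$, and the kernels of the maps $J_{k+1}\to J_k$ are vector groups. The condition $\lambda_v(Z,P)>k$ says that the image of $P$ lies in a certain closed subset $E_k$ of $J_k$, and $E_{k+1}$ maps into $E_k$.

Let $G_k$ be the Zariski closure of the image of $A(K)$ in $J_k$. We claim that $\dim G_k\le r+2g$. Write its identity component $G_k^0$ as an extension of a semiabelian variety $Q_k$ by a vector group $V_k$. Since the kernel of $J_k\to J_0$ is unipotent, $\dim Q_k\le g$. Consider the exact sequence
\[ \operatorname{Hom}(G_k^0,\mathbb G_a)\longrightarrow\operatorname{Hom}(V_k,\mathbb G_a)\longrightarrow\operatorname{Ext}(Q_k,\mathbb G_a). \]
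The last term has dimension at most $g$. The first has dimension at most $r$, because a homomorphism to $\mathbb G_a$ kills the image of $A_0$, and $G_k^0$ modulo this image has a Zariski dense subgroup with $r$ generators. So $\dim V_k\le r+g$, which proves the claim.

The maps $G_{k+1}\to G_k$ are surjective and their kernels are vector groups. By the claim, they are isomorphisms for all $k$ from some $k_0$ on. The sets $E_k\cap G_k$, for $k\ge k_0$, are thus identified with a decreasing sequence of closed subsets of $G_{k_0}$. This sequence is constant from some $k_1$ on. If $\lambda_v(Z,P)>k_1$, then $\lambda_v(Z,P)>k$ for every $k$, and so $P\in Z$.
\end{proof}

\end{document}
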